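\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand\themainthm{\Alph{mainthm}}
\numberwithin{equation}{section}

\newcommand\rmrk[1]{\medskip\par\noindent\emph{#1. }}
\newcommand\CC{\mathbb C}
\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\uhp{\mathfrak H}
\newcommand\re{\operatorname{Re}}
\newcommand\im{\operatorname{Im}}
\newcommand\sgn{\operatorname{sgn}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\db{\mathfrak d}
\newcommand\Do{\Delta^{\!\circ}}
\newcommand\A{\mathcal A}
\newcommand\G{\mathcal G}
\newcommand\Hs{\mathcal H}
\newcommand\K{\mathcal K}
\newcommand\W{\mathcal W}
\newcommand\Zs{\mathcal Z}
\newcommand\e{\varepsilon}
\newcommand\ph{\varphi}
\newcommand\sn[1]{\langle #1\rangle}

\begin{document}

\title{Fourier interpolation with derivatives of prime power order}
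\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cohn, Kumar, Miller, Radchenko and Viazovska asked whether a radial Schwartz function on $\RR^d$ is determined by the derivatives of order less than $k$ of the function and of its Fourier transform at the radii $\sqrt{kn}$. For $k\ge3$ the group attached to this problem is not discrete. We prove an interpolation formula with these nodes for every prime power $k$ and every sufficiently large even $d$, and for some further families of pairs $(k,d)$. In the lower dimensions of these families the formula holds after adding finitely many nodes.

The formula applies to the Schwartz functions that decay, together with their Fourier transform, like $|x|^{-A\log\log|x|}$ for a suitable constant $A$. This is slightly less than the whole Schwartz space. The proof rests on an exact cancellation among the group elements that fix a parabolic point, which comes from a $p$-adic integrality property of continued fractions.
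\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Radchenko and Viazovska \cite{RV} showed that an even Schwartz function $f$ on $\RR$ can be recovered from the values of $f$ and $\hat f$ at the points $\sqrt n$. Formulas with the same nodes hold for radial functions in higher dimensions \cite{BRS,St,GV}. In their proof of the universal optimality of the $E_8$ and Leech lattices, Cohn, Kumar, Miller, Radchenko and Viazovska \cite{CKMRV} recovered a radial Schwartz function on $\RR^8$ or $\RR^{24}$ from the values and first derivatives of $f$ and $\hat f$ at the radii $\sqrt{2n}$.

In \cite[Open Problem 7.1]{CKMRV} they asked whether this pattern continues: is a radial Schwartz function on $\RR^d$ determined by the radial derivatives
\[
f^{(j)}(\sqrt{kn}),\qquad \hat f^{(j)}(\sqrt{kn})\qquad(0\le j<k)\,?
\]
The proofs for $k=1,2$ solve functional equations for the group generated by $\tau\mapsto\tau+2/k$ and $\tau\mapsto-1/\tau$, with the help of modular forms for that group. For $k\ge3$ the group is not discrete, and there are no such forms to work with. As far as we know, no interpolation or uniqueness theorem with these nodes has been published for any $k\ge3$.

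We treat infinitely many orders $k$, selected by an arithmetic condition. Call a pair of integers $k\ge3$, $d\ge1$ \emph{admissible} in each of the following cases, where $p$ is a prime:
\begin{enumerate}
\item[a)] $k$ is a power of $p$, with $p=2$ or $p\equiv1\bmod4$, and $d$ is arbitrary;
\item[b)] $k$ is a power of $p\equiv3\bmod4$, and $d$ is even;
\item[c)] $k$ is twice a power of $p\neq2$, and $4\mid d$.
\end{enumerate}
Put $\Omega(t)=\log t\,\log\log t$ for $t\ge4$, and $\Omega(t)=\Omega(4)$ for $t\le4$. We use $\hat f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}\,dx$, and write a radial function as a function of the radius.

\begin{mainthm}\label{A}
Let $(k,d)$ be admissible.
\begin{enumerate}
\item[i)] There are a constant $A$, a finite set $S\subset[0,\infty)$, and bounded functions $a_{n,j},\tilde a_{n,j},c_s,\tilde c_s$ on $[0,\infty)$ with
\[
\sup_r\bigl(|a_{n,j}(r)|+|\tilde a_{n,j}(r)|\bigr)\ll e^{A\Omega(n)},
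\]
such that
\begin{align*}
f(r)={}&\sum_{n\ge1}\sum_{j=0}^{k-1}\Bigl(a_{n,j}(r)f^{(j)}(\sqrt{kn})+\tilde a_{n,j}(r)\hat f^{(j)}(\sqrt{kn})\Bigr)\\
&+\sum_{s\in S}\bigl(c_s(r)f(s)+\tilde c_s(r)\hat f(s)\bigr)
\end{align*}
for every radial Schwartz function $f$ on $\RR^d$ for which $f$ and $\hat f$ are $O(e^{-8A\Omega(|x|)})$. The series converges absolutely and uniformly.
\item[ii)] There is a number $d_0(k)$ such that one can take $S=\emptyset$ if $d\ge d_0(k)$.
\end{enumerate}
\end{mainthm}

So in this class of functions the answer to the question is positive in large admissible dimensions, and positive up to a finite-dimensional space in all admissible dimensions. The data have only a finite amount of redundancy:

\begin{mainthm}\label{B}
Let $(k,d)$ be admissible. The polynomially bounded families $(b_{n,j},\tilde b_{n,j})$ such that
\[
\sum_{n\ge1}\sum_{j=0}^{k-1}\Bigl(b_{n,j}f^{(j)}(\sqrt{kn})+\tilde b_{n,j}\hat f^{(j)}(\sqrt{kn})\Bigr)=0
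\]
for all radial Schwartz functions $f$ on $\RR^d$ form a space of finite dimension.
\end{mainthm}

\rmrk{Remarks}
(a) Theorem~\ref{A} falls short of the question as it was posed, which concerns all Schwartz functions. That would require $\log t$ in place of $\Omega(t)=\log t\,\log\log t$. We do not know whether the factor $\log\log t$ can be removed for all admissible pairs, nor whether $S$ can always be taken empty.

(b) In the dimensions $8$ and $24$, Part~i) applies to all orders $3\le k\le11$ and to infinitely many others.

(c) As in the cases $k=1,2$, there is on average one datum for $f$ and one for $\hat f$ per unit interval of $r^2$. For $d=1$ this is the critical density in Kulikov's theorem \cite{Ku}.

\rmrk{The method}
A solution of the functional equations is determined, through a branching continued fraction algorithm, by its restriction to the fundamental domain of the theta group. This reduces existence to a Fredholm problem for $\partial/\partial\bar\tau$, for all $k$ and $d$.

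The main difficulty is the growth of the solutions. The algorithm has a neutral fixed point at the cusp $1$. Branches that leave this point can return to it exactly, and each return threatens to cost another power of $1/\im\tau$. If only one prime occurs in the denominators, then every return is an integral translation followed by a dilation, in the local coordinate at the cusp. For admissible pairs this allows us to cancel the returns.

\rmrk{Comparison with earlier work}
Talebizadeh Sardari \cite{Sa} obtained formulas with higher derivatives in the plane, for other nodes, attached to discrete triangle groups. The theorems of Kulikov, Nazarov and Sodin \cite{KNS} need no group, but concern simple nodes whose density is not critical. The reduction to functional equations that we use is that of \cite{RV,CKMRV}.

\rmrk{Overview of the paper}
Section~\ref{s-def} sets up the functional equations, and Section~\ref{s-sol} solves them with a weak bound. Section~\ref{s-ret} contains the arithmetic, and leads to an identity at the cusp. Its coefficients are estimated in Section~\ref{s-size}. In Section~\ref{s-gr} we use the identity to improve the bound on the solutions. The theorems are proved in Section~\ref{s-pf}.

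\section{Definitions and notations}\label{s-def}

\subsection{Operators}
Let $\uhp$ be the upper half-plane, and write $y=\im\tau$. We fix $k\ge3$, the weight $\kappa=d/2$, and a sign $\sigma=\pm1$. For functions $F$ on $\uhp$ put
\[
(F|T^b)(\tau)=F(\tau+b),\qquad (F|W)(\tau)=\sigma\,(\tau/i)^{-\kappa}F(-1/\tau),
\]
and $\|F\|(\tau)=y^{\kappa/2}|F(\tau)|$. The operators act on the right. We have $W^2=1$ and $\|F|W\|(\tau)=\|F\|(-1/\tau)$. With $\nu=(-1)^{k-1}$ we write
\[
\Delta=(1-T^{-2/k})^k=1+\Do-\nu T^{-2},\qquad
\Do=\sum_{0<j<k}(-1)^j\binom kj\,T^{-2j/k}.
\]

Let $\G$ be the Banach space of holomorphic functions $G$ on $\uhp$ with
\[
G|W=-G,\qquad |G|_\G:=\sup_\tau\Bigl(\frac y{1+|\tau|^2}\Bigr)^{\kappa/2}\|G\|(\tau)<\infty .
\]
For $G\in\G$ we want to solve
\begin{equation}\label{sys}
P|\Delta=0,\qquad P|(1-W)=G .
\end{equation}

The operator $\db=y^2\,\partial/\partial\bar\tau$ commutes with $T^b$. It intertwines $W$ with the corresponding operator for the pair $(\kappa-2,-\sigma)$. On functions of the type $\db F$ we always understand $W$ and $\|\cdot\|$ with respect to that pair. By $\W$ we denote the class of locally bounded functions $F$ for which the distribution $\db F$ is locally bounded.

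\subsection{Regions}
Put
\[
\Sigma=\{\tau\in\uhp:|\re\tau|<1\},\quad D=\{\tau\in\Sigma:|\tau|>1\},\quad U=\{\tau\in\uhp:|\tau|<1\}.
\]
The set $D$ is a fundamental domain of the theta group, which is the free product of the groups generated by $\tau\mapsto\tau+2$ and $\tau\mapsto-1/\tau$. We denote by $\sn P_y$ the essential supremum of $\|P\|$ on the part $\im\tau\ge y$ of $\Sigma$. For functions considered on $D$ or $U$ the supremum is taken over the corresponding part of that set.

If $P|\Delta=0$, then $n\mapsto P(\tau+2n/k)$ is a polynomial of degree less than $k$. Lagrange interpolation gives
\begin{equation}\label{lag}
\|P\|(\tau)\ll_k(1+|\re\tau|)^{k-1}\sn P_{\im\tau}.
\end{equation}

Let $\theta=k/(k+1)$. For $\tau'\in\CC$ we have
\begin{equation}\label{side}
\re\tau'<-1,\ \ |\tau'|^2<\theta^{-1}\ \Longrightarrow\ |\tau'+2j/k|^2\le\theta\quad(0<j<k),
\end{equation}
since $|\tau'+2j/k|^2\le|\tau'|^2-4j(k-j)/k^2<1-1/k$.

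\section{Solution of the functional equations}\label{s-sol}

In this section $k\ge3$ and $d\ge1$ are arbitrary. We write $\Xi(y)$ for a function of the form $\exp(C\log^2(10/y))$, where $C$ depends only on $k$ and may change from line to line.

\subsection{Extension from the fundamental domain}
Fix a smooth function $\psi_0:\RR\to[0,1]$ that equals $1$ up to $1/(400k)$ and vanishes from $1/(200k)$ on. Put $\psi(\tau)=\psi_0(\re\frac1{1-\tau})$. Then $\psi=1$ near the right side of $D$, and $\psi=0$ near the unit circle. On the part $y\le5$ of $D$, the support of $\psi$ lies in $\re\tau>1-1/(5k)$. We have $y\,|\partial\psi/\partial\bar\tau|\ll_k1/y$.

\begin{lem}\label{l-ext}
Let $\Phi$ on $D$ and $G$ on $U$ be measurable. Suppose that $\Phi=0$ for $y>4$, and that $b(y)=\sn\Phi_y+\sn G_y$ is finite for all $y>0$. Then there is a unique locally bounded function $P=\Ext(\Phi,G)$ on $\uhp$ that vanishes for $y>4$ and satisfies almost everywhere
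\[
P|\Delta=0,\qquad P=P|W+G\ \text{ on }U,\qquad P+\psi\cdot P|\Do=\Phi\ \text{ on }D.
\]
Moreover $\sn P_y\le\Xi(y)\,b(y)$ for $y\le4$. All this holds for any real weight.
\end{lem}

\begin{proof}
Suppose that $P$ is known above height $y/\theta$. We show that the equations determine $P(\tau)$ for $\tau\in\Sigma$ with $\im\tau\ge y$, in the following order. The first equation then extends $P$ horizontally.
\begin{enumerate}
\item[a)] If $\tau\in D$ and $\psi(\tau)=0$, then $P(\tau)=\Phi(\tau)$.
\item[b)] If $|\tau|^2\le\theta$, then $-1/\tau$ has height at least $y/\theta$ and modulus at most $1/y$. So $\|P\|(\tau)\ll\sn G_y+y^{1-k}\sn P_{y/\theta}$, by \eqref{lag}.
\item[c)] If $\theta<|\tau|^2<1$ and $|\re\tau|\le1-9/(5k)$, then $-1/\tau$ falls under a).
\item[d)] If $\tau\in D$ and $\psi(\tau)\ne0$, then the points $\tau-2j/k$ with $0<j<k$ have real part at most $1-9/(5k)$ in absolute value. They fall under a)--c).
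\item[e)] In the remaining case $\theta<|\tau|^2<1$, and we may assume $\re\tau>0$, the other side being similar. Either $\tau'=-1/\tau$ lies in $D$, or $\re\tau'<-1$. In the latter case $P(\tau')$ is $\nu P(\tau'+2)$ plus a combination of values at points that fall under b), by \eqref{side}. The step $\tau\mapsto\tau'+2$ increases the height and lowers $1/(1-\tau)$ by $1$. Since $\frac12<\re\frac1{1-\tau}\le1/\im\tau$ on $U$, we reach an earlier case after at most $1/y+1$ such steps.
\end{enumerate}
These rules define $P$ recursively, and they are equivalent to the equations. They give $\sn P_y\ll_ky^{-k}\bigl(b(y)+\sn P_{y/\theta}\bigr)$. Iterate this $O(\log(10/y))$ times.
\end{proof}

\begin{lem}\label{l-reg}
Suppose in addition that $G\in\W$ on $\uhp$ with $G|W=-G$, and that $\Phi\in\W$ on a neighbourhood of the closure of $D$ in $\uhp$. Suppose that $\Phi=0$ for $y>7/2$, that $\Phi=\nu\,\Phi|T^{-2}$ near the right side of $D$, and that $\Phi|(1-W)=G$ near the unit circle. Then $P=\Ext(\Phi,G)$ is in $\W$, satisfies \eqref{sys}, and
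\begin{equation}\label{dP}
\db P=\Ext\bigl(\db\Phi-\db\psi\cdot P|\Do,\ \db G\bigr).
\end{equation}
\end{lem}

\begin{proof}
Both $P|(1-W)$ and $G$ change sign under $W$. They agree on $U$, and hence on $\uhp$.

We have $P=0$ for $y>7/2$. Suppose that $P\in\W$ above some height $y_0>0$. By compactness and $P|\Delta=0$, it suffices to show that $P\in\W$ near each point of the closure of $\Sigma$ at height $y_0$.

Near points of $U$ this follows from $P=P|W+G$. Near points of the unit circle we have $P=\Phi$ on the outside, and $P=\Phi|W+G=\Phi$ on the inside. Near points of $D$ outside the support of $\psi$ we have $P=\Phi$. This covers all points with $|\re\tau|\le1-9/(5k)$.

Near the other points of $D$ we therefore can use $P=\Phi-\psi\cdot P|\Do$. This formula persists just beyond the right side, where $P=\nu\Phi|T^{-2}-P|\Do$. It follows that $\nu P|T^{-2}=P+P|\Do=\Phi$ near the right side, and this takes care of the left side.

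Finally, \eqref{dP} follows by applying $\db$ to the equations in Lemma~\ref{l-ext}.
\end{proof}

\subsection{An equivariant Cauchy transform}
For real $r>2$ put
\[
(C_r\omega)(\tau)=\frac1\pi\int_\uhp\frac{\omega(z)}{\tau-z}\Bigl(\frac{z-\bar z}{\tau-\bar z}\Bigr)^{r-1}d\mathrm{vol}(z),
\]
with the hyperbolic measure and the principal branch. With $t=|\tau-z|/|\tau-\bar z|$ we have $1-t^2=4y\im z/|\tau-\bar z|^2$, and hence
\begin{equation}\label{Cr}
y^{r/2}|C_r\omega(\tau)|\le\int_\uhp(\im z)^{r/2-1}|\omega(z)|\,\frac{(1-t^2)^{r/2}}{2\pi t}\,d\mathrm{vol}(z).
\end{equation}
The kernel in \eqref{Cr} has total mass $4\int_0^1(1-t^2)^{r/2-2}\,dt$. This is finite, and tends to $0$ as $r\to\infty$.

If the right hand side of \eqref{Cr} is locally bounded, then $\db C_r\omega=\omega$, because $1/(\pi\tau)$ is a fundamental solution of $\partial/\partial\bar\tau$. If both variables are moved by an element of $\mathrm{SL}_2(\RR)$ with automorphy factor $j$, then the kernel of $C_r$ is multiplied by $j(\tau)^rj(z)^{2-r}$. So $C_r$ intertwines the actions in the weights $r-2$ and $r$.

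\subsection{Holomorphic solutions}
Put $\eta=\pi/40$.

\begin{prop}\label{p-sol}
There is a closed subspace $\G_0\subset\G$ of finite codimension such that for each $G\in\G_0$ the system \eqref{sys} has a holomorphic solution with $\|P\|\ll|G|_\G\,e^{2\eta/y}$ on $\Sigma$. If $d\ge d_0(k)$, then $\G_0=\G$.
\end{prop}

\begin{proof}
Let $\vartheta_2,\vartheta_3,\vartheta_4$ be Jacobi's theta constants, with $\vartheta_3=\sum_ne^{\pi in^2\tau}$. The function $\Theta=\vartheta_3^{1/10}(\vartheta_2\vartheta_4)^3$ has no zeros. It is a modular form of weight $s_0=61/20$ for the theta group, with a unitary multiplier system. At the cusps $\pm1$ only $\vartheta_3$ vanishes, and $\vartheta_3(1-1/w)=(w/i)^{1/2}\vartheta_2(w)$. So on the part $y\le4$ of $D$,
\[
y^{s_0/2}|\Theta(\tau)|\asymp1/\varpi(y),\qquad\text{where }\varpi(y)=y^{s_0/2}e^{\eta/y}.
\]

Let $\Hs$ be the Banach space of functions $\omega$ of type $(\kappa-2,-\sigma)$ that vanish for $y>4$ and satisfy $\omega|\Delta=0$ and $\omega|W=\omega$, with the norm $\operatorname{ess\,sup}_\Sigma\|\omega\|/\varpi$. We construct an approximate right inverse of $\db$ on $\Hs$. Let $\omega\in\Hs$ have norm at most $1$. Until the last step the implied constants depend only on $k$, and $\e$ denotes a finite quantity, depending on $k$ and $d$, that tends to $0$ as $d\to\infty$.

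\rmrk{Two model problems}
Write $\omega=\omega_1+\omega_2$, with $\omega_1$ supported in $y\le3$ and $\omega_2$ in $3\le y\le4$. Put $\Phi_\omega=\omega_1+\psi\cdot\omega_1|\Do$ on $D$. Then
\begin{equation}\label{om1}
\omega_1=\Ext\bigl(\Phi_\omega,\,-\omega_2|(1-W)\bigr).
\end{equation}
Extend $\Phi_\omega$ to $\uhp$ by $\Phi_\omega|W=\Phi_\omega$ and $\Phi_\omega|T^2=\nu\Phi_\omega$, and put
\[
\Phi=\Theta^{-1}C_{\kappa+s_0}(\Theta\Phi_\omega),\qquad\Psi=C_{\kappa+k+2}\,\omega_2 .
\]
The function $y^{(\kappa+s_0)/2-1}|\Theta\Phi_\omega|$ is invariant under the theta group and is $O(1)$. So $\db\Phi=\Phi_\omega$, $\Phi|W=\Phi$, $\Phi|T^2=\nu\Phi$, and $\|\Phi\|\le\e\varpi$ on the part $y\le4$ of $D$.

Likewise $\db\Psi=\omega_2$ and $\Psi|\Delta=0$. For $\tau\in\Sigma$ we find from \eqref{lag} and \eqref{Cr} that
\[
\|\Psi\|(\tau)\ll\int_{3\le\im z\le4}\frac{(1-t^2)^{\kappa/2}}{t\,|\tau-\bar z|^3}\,d\mathrm{vol}(z).
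\]
The integral is bounded uniformly in $\tau$. For $\kappa>2$ it is also bounded by a constant times the mass of the kernel in \eqref{Cr} with $r=\kappa$. So $\|\Psi\|\le\e$ on $\Sigma$.

\rmrk{Patching}
Choose smooth cut-off functions of $y$, with $\beta_1=1$ for $y\le3$ and $\beta_1=0$ for $y\ge7/2$, and with $\beta_2=0$ for $y\le2$ and $\beta_2=1$ for $y\ge3$. Put
\[
P_1=\Ext\bigl(\beta_1\Phi,\,-(\beta_2\Psi)|(1-W)\bigr),\qquad Q\omega=\beta_2\Psi+P_1 .
\]
Lemma~\ref{l-reg} applies, and $Q\omega$ solves \eqref{sys} with $G=0$. By \eqref{dP} and \eqref{om1} we have $\db Q\omega=\omega+\K\omega$, where, with $\chi=\db\beta_2\cdot\Psi$,
\[
\K\omega=\chi+\Ext\bigl(\db\beta_1\cdot\Phi-\db\psi\cdot P_1|\Do,\ -\chi|(1-W)\bigr).
\]

\rmrk{The error term}
In both extensions the second argument has $\|\cdot\|\ll\e y^{1-k}$ on $U$. Lemma~\ref{l-ext} gives $\sn{P_1}_y\le\e\,\Xi(y)e^{\eta/y}$. If $\tau\in D$ is in the support of $\psi$ and $y$ is small, then the points $\tau-2j/k$ fall under b) in the proof of that lemma. So on the support of $\psi$ in $D$ we have $\|P_1|\Do\|\le\e\,\Xi(y)e^{\theta\eta/y}$. A second application of Lemma~\ref{l-ext} gives
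\begin{equation}\label{Kom}
\sn{\K\omega}_y\le\e\,\Xi(y)\,e^{\theta\eta/y}.
\end{equation}
Since $\theta<1$, the operator $\K$ is bounded on $\Hs$, with norm less than $1$ if $d\ge d_0(k)$.

It is also compact. Indeed, $\Phi$, $\Psi$, $\db\Phi$ and $\db\Psi$ are locally bounded, uniformly in $\omega$. By the Cauchy--Pompeiu formula the functions $\Phi$ and $\Psi$ therefore range over sets that are relatively compact for locally uniform convergence. For fixed $y_0$ the quantity $\sn{\K\omega}_{y_0}$ is controlled by the suprema of $\Phi$ and $\Psi$ on a compact set. By \eqref{Kom}, the contribution of $y<y_0$ to the norm tends to $0$ uniformly as $y_0\to0$.

So $(1+\K)\Hs$ is closed and of finite codimension, and it equals $\Hs$ if $d\ge d_0(k)$.

\rmrk{Conclusion}
For $G\in\G$ put
\[
\chi_0(\tau)=(1-\psi(\tau))(1-\psi(-\bar\tau))\beta_1(y),\qquad P_0=\Ext(\chi_0G/2,\,G).
\]
By Lemma~\ref{l-reg} the function $P_0$ solves \eqref{sys}. Both $\sn{P_0}_y$ and $\sn{\db P_0}_y$ are $\ll|G|_\G\,y^{-\kappa/2}\Xi(y)$. So $G\mapsto\db P_0$ is a bounded map $\G\to\Hs$. Let $\G_0$ be the inverse image of $(1+\K)\Hs$. For $G\in\G_0$ we can write $\db P_0=(1+\K)\omega$ with $\omega$ of norm $\ll|G|_\G$. Then $P=P_0-Q\omega$ is holomorphic and has the required properties.
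\end{proof}

\subsection{Related work}
For $k=1$ the system \eqref{sys} asks for a modular integral on the theta group; see Knopp \cite{Kn}, and \cite{BRS,GV}. Up to a constant, the kernel of $C_r$ is the kernel $K_{2-r}$ that Bruggeman, Choie and Diamantis \cite[\S6]{BCD} use to pass between automorphic forms of arbitrary weight and cocycles.

\section{Returns to the cusp}\label{s-ret}

From now on $(k,d)$ is admissible, so that $2/k\in\ZZ[1/p]$. Constants may depend on $k$ and $d$. Put
\[
\zeta=e^{\pi id/4},\qquad\mu=\nu\sigma\zeta .
\]

\subsection{Terms}
A \emph{term} is an element $g$ of the group of operators generated by $T^{2/k}$, $W$ and the scalars of modulus $1$. It has a matrix $\gamma_g\in\mathrm{SL}_2(\ZZ[1/p])$, defined up to sign, and $\|F|g\|=\|F\|\circ\gamma_g$. Terms with the same matrix are proportional, and terms with different matrices are linearly independent. So the algebra $\A$ spanned by the terms has an $\ell^1$-norm $|\cdot|_1$. We consider the right ideal
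\[
I=\Delta\A+(1-W)\A .
\]

With a term $g$ we associate the vector $v(g)=\gamma_g\binom11$, the \emph{slope} $a(g)=\gamma_g1$, and the \emph{gain} $\rho(g)=|v(g)|_\infty^{-2}$. We say that $g$ has \emph{height} at most $H$ if, for some power $q\le H$ of $p$, the entries of $q\gamma_g$ are integers of absolute value at most $H$.

For $a\in\RR$ put $F_a(w)=(w/i)^{-\kappa}F(a-1/w)$, so that $\|F_a\|(w)=\|F\|(a-1/w)$. For $\lambda>0$ and $m\in\RR$ define the operator $[a,\lambda,m]$ by
\[
\bigl(F|[a,\lambda,m]\bigr)_1(w)=\lambda^{\kappa/2}F_a\bigl(\lambda(w-m)\bigr).
\]
A term with $v(g)=\binom{ax}x$ and $x\ne0$ is a multiple of $[a,x^2,m]$, where $mx$ is the lower left entry of $\gamma_g$. We have $[1,1,0]=1$ and
\begin{equation}\label{TW}
\begin{aligned}
T^b[a,\lambda,m]&=[a+b,\lambda,m],\\
W[a,\lambda,m]&=\sigma\zeta^{\sgn a}\Bigl[-\frac1a,\ \lambda a^2,\ m+\frac1{\lambda a}\Bigr]\qquad(a\ne0).
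\end{aligned}
\end{equation}
To see the second formula, let $\tau=a-1/w$ and $w'=a^2(w-1/a)$. Then $-1/\tau=-1/a-1/w'$ and $(w/i)(\tau/i)/(w'/i)=1/(ai)$. The branch is found by letting $w\to i\infty$.

The term $u=\nu WT^{-2}=\mu^{-1}[1,1,-1]$ acts by $(F|u)_1(w)=\mu^{-1}F_1(w+1)$. It satisfies
\begin{equation}\label{basic}
1-u+\Do=\Delta+(1-W)\nu T^{-2}\in I .
\end{equation}

\subsection{Paths}
Let $g$ have slope $a$ with $0<|a|<1$, and put $a'=-1/a$. Let $b_1,\dots,b_k$ be the $k$ points of $(a'+\frac2k\ZZ)\cap[-1,1]$ nearest to $a'$, and let $l_1,\dots,l_k$ be their Lagrange polynomials. We define
\[
Eg=\sum_{i=1}^kl_i(a')\,T^{b_i-a'}Wg .
\]
The terms of $Eg$ have slopes $b_i$ and gain $\rho(g)/a^2$, and $|Eg|_1\ll|a|^{1-k}$. The Laurent polynomial $1-\sum_il_i(a')T^{b_i-a'}$ in $T^{2/k}$ is divisible by $\Delta$. Hence
\begin{equation}\label{gEg}
g-Eg=(1-W)g+\Delta V_g ,
\end{equation}
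where $V_g$ is a combination of terms $T^bWg$ with $b\ll1/|a|$.

Start with $\Do$, and apply $E$ as long as the slope is not $0$ or $\pm1$. The resulting terms correspond to \emph{paths} $(a_1,\dots,a_{n+1})$ of successive slopes, with $a_1=1-2j/k$. Put $x_0=1$ and $x_i=a_1\cdots a_i$. These numbers are coordinates of the vectors of the terms, so they lie in $\ZZ[1/p]$. They satisfy
\begin{equation}\label{rec}
x_{i+1}+x_{i-1}\in\tfrac2k\,x_i\ZZ .
\end{equation}
By \eqref{TW} the path contributes
\begin{equation}\label{path}
\mathrm{wt}\cdot\sigma^n\zeta^s\,[a_{n+1},x_n^2,m],\qquad s=\sum_{i=1}^n\sgn a_i,\qquad m=\sum_{i=1}^n\frac1{x_{i-1}x_i}.
\end{equation}
Here $\mathrm{wt}$ is the product of $(-1)^j\binom kj$ and the Lagrange coefficients along the path. We call the path a \emph{return} if $a_{n+1}=\pm1$.

\begin{lem}\label{l-int}
For each return we have $|x_n|=p^{-r}$ with $r\ge1$, and $m\in\ZZ$.
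\end{lem}

\begin{proof}
The vector of the final term is $\pm\binom{\pm x_n}{x_n}$, and its coordinates generate the unit ideal of $\ZZ[1/p]$. So $x_n$ is a unit, and $|x_n|<1$. Since $mx_n$ is a matrix entry, we have $m\in\ZZ[1/p]$.

On the other hand $x_i\in\ZZ[1/p]$ and $0<|x_i|\le1$. So the numerator of $x_i$ in lowest terms is prime to $p$, and $1/x_i$ is $p$-integral. By \eqref{path} the number $m$ is $p$-integral too. Hence $m\in\ZZ$.
\end{proof}

This is the step that needs a single prime in the denominators.

\subsection{Cancellation of the returns}
Put $D_\lambda=[1,\lambda,0]$. If $m$ and $1/\lambda$ are integers, then
\[
[1,\lambda,m]=\mu^{-m}D_\lambda u^{-m},\qquad
W[-1,\lambda,m]=\nu\mu^{1/\lambda-1-m}D_\lambda u^{1/\lambda-m}.
\]
So a term $g$ proportional to $[\pm1,\lambda,m]$ satisfies
\begin{equation}\label{cg}
g\equiv c(g)\,D_\lambda\mod\ \CC\,(1-W)g+D_\lambda\,\CC[u^{\pm1}]\,(1-u).
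\end{equation}
Here $c$ is linear, with $c([1,\lambda,m])=\mu^{-m}$ and $c([-1,\lambda,m])=\nu\mu^{1/\lambda-1-m}$.

We speak of the \emph{dyadic case} if $p=2$ and $\mu\ne1$.

\begin{lem}\label{l-canc}
Outside the dyadic case, the values of $c$ on the contributions of a return $(a_i)$ and of its mirror image $(-a_i)$ add up to zero.
\end{lem}

\begin{proof}
We have $\mu^{1/\lambda-1}=1$, since either $\mu=1$, or $\mu^8=1$ and $1/\lambda$ is an odd square. Say that $a_{n+1}=1$. Passing to the mirror image multiplies $\mathrm{wt}$ by $(-1)^k=-\nu$, and changes the signs of $s$ and $m$. So the sum in question is
\[
\mathrm{wt}\cdot\sigma^n\bigl(\zeta^s\mu^{-m}-\zeta^{-s}\mu^m\bigr)=\mathrm{wt}\cdot\sigma^n(\nu\sigma)^m\bigl(\zeta^{s-m}-\zeta^{m-s}\bigr).
\]
It vanishes if $4\mid d(s-m)$. This settles the case $4\mid d$, which includes the case $p=2$, $\mu=1$.

In the remaining cases $k$ is odd. Then \eqref{rec} shows that the numbers $e_i=|x_i|$ are $2$-adic units. For such units $1-1/(ee')\equiv e-e'\bmod4$, and both sides are even. Since $\sgn a_i=\sgn(x_{i-1}x_i)$, we get
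\[
s-m=\sum_{i=1}^n\sgn(a_i)\Bigl(1-\frac1{e_{i-1}e_i}\Bigr)\equiv e_0-e_n=1-p^{-r}\pmod4 .
\]
So $s-m$ is even, and it is divisible by $4$ if $p\equiv1\bmod4$.
\end{proof}

\rmrk{Example}
For $k=3$ the returns with $r=1$ are $(\frac13,-1)$ and its mirror image. The first has $\mathrm{wt}=-30$, $s=1$ and $m=3$. The two cancel precisely when $d$ is even.

\rmrk{The dyadic case}
Here we eliminate the returns in another way. If $1/\lambda=4^r$ with $r\ge1$, then $\mu_\lambda=\mu^{1/\lambda-1}$ is an eighth root of unity different from $1$. We have $uD_\lambda=\mu_\lambda D_\lambda u^{1/\lambda}$. For a term $g$ proportional to $[\pm1,\lambda,m]$, with such a $\lambda$ and with $m\in\ZZ$, we define
\[
Eg=-\frac{c(g)}{1-\mu_\lambda}\,\Do D_\lambda .
\]
Its terms have the same gain as $g$, and $|Eg|_1\le2^{k+1}$. Moreover
\begin{equation}\label{dy}
c(g)D_\lambda-Eg=\frac{c(g)}{1-\mu_\lambda}\Bigl((1-u+\Do)D_\lambda-\mu_\lambda D_\lambda(1-u^{1/\lambda})\Bigr).
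\end{equation}
So in the dyadic case a path starts again after each return. Since $[a,\lambda',m']D_\lambda=[a,\lambda'\lambda,m'/\lambda]$, Lemma~\ref{l-int} remains true for the later returns.

\smallskip
On all other terms of slope $0$ or $\pm1$ we put $E=0$.

\subsection{The identity at the cusp}
\begin{lem}\label{l-ht}
There is a constant $C$ such that for $L\ge2$ the following holds. If a term of gain at most $L$ occurs in $E^n\Do$, then $n\le L^C$ and the term has height at most $L^C$.
\end{lem}

\begin{proof}
A step from a slope with $0<a_i^2\le\theta$ multiplies the gain by at least $1/\theta$. So there are $O(\log L)$ such steps. If $\theta<a_i^2<1$, then \eqref{side} shows that either the step is by the integral matrix of $T^{\pm2}W$, or $a_{i+1}^2\le\theta$. There are also only $O(\log L)$ new starts. Each step multiplies the denominator by at most $k$, and $D_\lambda$ has denominator at most $\lambda^{-1/2}$. So the matrices along the path have a common denominator $q\le L^{O(1)}$.

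The second coordinates of their vectors lie in $q^{-1}\ZZ$. They decrease strictly in absolute value, except at new starts. This bounds $n$. By \eqref{TW} we have $|m|\le nL$, and this bounds the matrix entries.
\end{proof}

So the series $\Zs=\sum_{n\ge0}E^n\Do$ has only $L^{O(1)}$ different matrices of gain at most $L$, each with a finite total coefficient. Let $Z(L)$ be the maximum of $1$ and the absolute values of these total coefficients.

\begin{prop}\label{p-id}
There is a constant $C_1\ge1$ such that for each $L\ge4$ there are $R,B,V,V'\in\A$ with
\begin{equation}\label{id}
(1+R)(1-u)+B=\Delta V+(1-W)V'
\end{equation}
and with the following properties.
\begin{enumerate}
\item[i)] All terms of $R,B,V,V'$ have finite slope and height at most $L^{C_1}$. The norms $|B|_1$ and $|V'|_1$ are at most $L^{C_1}Z(L)$.
\item[ii)] $R=\sum_\rho R_\rho$, where $\rho$ runs over the numbers $p^{2r}\le L$ with $r\ge1$. The terms of $R_\rho$ have slope $1$, gain $\rho$ and height at most $\rho^{C_1}$, and $|R_\rho|_1\le\rho^{C_1}Z(\rho)$.
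\item[iii)] Each term of $B$ either has slope $0$ and gain at least $1$, or has slope in $[-1,1]$ and gain larger than $L$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Zs_L$ be the part of $\Zs$ of gain at most $L$. Since $E$ does not decrease the gain,
\[
\Do=(1-E)\Zs_L+(\text{the part of $E\Zs_L$ of gain}>L).
\]
Let $B$ be the second summand together with the part of $\Zs_L$ of slope $0$. The terms of $\Zs_L$ with $0<|a|<1$ contribute elements of $I$, by \eqref{gEg}.

The terms of slope $\pm1$ and gain $\rho=1/\lambda$ contribute an element of $I$ plus $R_\rho(1-u)$, with $R_\rho\in D_\lambda\CC[u^{\pm1}]$. Outside the dyadic case this follows from \eqref{cg} and Lemma~\ref{l-canc}. In the dyadic case it follows from \eqref{cg}, \eqref{dy} and \eqref{basic}. The exponents of $u$ that occur are $\rho^{O(1)}$.

Now \eqref{basic} gives \eqref{id}. The bounds follow from Lemma~\ref{l-ht}, since a non-zero slope of a term of height at most $H$ has absolute value at least $1/(2H)$.
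\end{proof}

\subsection{Related work}
Right ideals in a group algebra are used in \cite{CKMRV} to organize the functional equations for $k=2$. There the quotient has finite dimension, and the equations become those of a vector-valued modular form. Proposition~\ref{p-id} is a substitute at the cusp $1$: for a solution $P$ of \eqref{sys}, the function $P|(1+R)$ is almost invariant under $u$.

\section{The size of the coefficients}\label{s-size}

A path may also come very close to the slopes $\pm1$ without reaching them. It then stays there for many steps. To estimate $Z(\Lambda)$ we handle these stretches with the identity \eqref{id}, for some $L\le\Lambda^{1/2}$.

\subsection{Two lemmas}
Put $\delta=1/(10C_1)$.

\begin{lem}\label{l-near}
There is a constant $\ell_0\ge36^{1/\delta}$ with the following property. Let $\ell\ge\ell_0$, let $w\in\CC$ satisfy $\ell/3\le|w|\le3\ell$, and put $\tau=1-1/w$. If $h$ is a term with finite slope $a$ and height at most $\ell^{1/10}$, then
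\[
\ell^{-2}\le|\gamma_h\tau-a|\le\ell^{-3/4},\qquad\gamma_h\tau\notin\tfrac1k\ZZ,\qquad
\Bigl|\gamma_h\binom\tau1\Bigr|_\infty^2\le\frac2{\rho(h)}.
\]
\end{lem}

\begin{proof}
Put $H=\ell^{1/10}$. We have $\gamma_h\tau-a=-1/(x^2(w-m))$, with $1/H\le|x|\le2H$ and $|m|\le H$. This gives the first statement. The second follows, because the distance from $a$ to $\frac1k\ZZ$ is $0$ or at least $1/(2kH)$. For the third, note that $\gamma_h\binom\tau1=v(h)+O(H/\ell)$ and $|v(h)|_\infty\ge1/H$.
\end{proof}

\begin{lem}\label{l-num}
There is an absolute constant $\Lambda_0$ with the following property. Let $\Lambda\ge\Lambda_0$, $A>0$, and $N=A(\log\log\Lambda-\frac1{10})$. Then
\[
e^{A\Omega(\rho)}\,(\rho/c)^{-N}\le\rho^{-A/10}\qquad\text{for }c\in\{2,6\}\text{ and }c^2\le\rho\le\Lambda^{1/2}.
\]
\end{lem}

\begin{proof}
Put $t=\log\rho$ and $t_1=\log\Lambda$. The logarithm of the left hand side, divided by $A$, is at most $-t\log(t_1/t)+\log c\,\log t_1+t/10$. For large $t_1$ we have $\log c\,\log t_1\le\frac23t\log(t_1/t)$ at $t=2\log c$ and at $t=t_1/2$, and by concavity also in between. It remains to note that $\frac13\log2-\frac1{10}>\frac1{10}$.
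\end{proof}

We take $\Lambda_0$ so large that also $N\ge A$ and $\log\Lambda\le\Lambda^{1/40}$ for $\Lambda\ge\Lambda_0$.

\subsection{The estimate}
\begin{prop}\label{p-Z}
If $A$ is large enough, then $Z(\Lambda)\le e^{A\Omega(\Lambda)}$ for all $\Lambda\ge4$.
\end{prop}

\begin{proof}
For $\Lambda\le\Lambda_0$ this holds if $A$ is large. So let $\Lambda>\Lambda_0$, and assume the estimate up to $\Lambda^{1/2}$. The conditions that we impose on $A$ will not depend on $\Lambda$. Let $N$ be as in Lemma~\ref{l-num}, and put $K=\Lambda^{A/20}$.

\rmrk{A linear form}
Fix a term $g_*$ of gain at most $\Lambda$. For a term $g$ with slope in $[-1,1]$, let $\ph(g)$ be the coefficient of $g_*$ in $\sum_nE^ng$. The sum defining it is finite, as in Lemma~\ref{l-ht}. For finite slopes outside $[-1,1]$ put $\ph(g)=\ph(EWg)$, which is Lagrange extrapolation. For slope $\infty$ put $\ph(g)=0$. This linear form on $\A$ has the following properties.
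\begin{enumerate}
\item[a)] $\ph(g)=0$ if $\rho(g)>\Lambda$.
\item[b)] $|\ph(g)-\ph(Eg)|\le1$ if $|a(g)|\le1$.
\item[c)] $|\ph(g)-\ph(Wg)|\le1$ if $a(g)\ne0,\pm1,\infty$.
\item[d)] $\ph(\Delta g)=0$ if $a(g)\in\RR\smallsetminus\frac1k\ZZ$.
\end{enumerate}
Property d) holds because such a coset of $\frac2k\ZZ$ has exactly $k$ points in $[-1,1]$.

Put $a_0=1-1/(\ell_0+1)$, and choose $C_2\ge2C_1$ with $a_0^{-2C_2}\ge k$. Let $\mathcal T$ be the set of terms $g$ with finite slope and $\rho(g)\ge1$ for which $v(g)$ has a denominator at most $k\rho(g)^{C_2}$. We claim that
\begin{equation}\label{claim}
|\ph(g)|\le KX^N\quad\text{for }g\in\mathcal T,\qquad\text{where }X=\Lambda/\rho(g).
\end{equation}
The terms of $\Do$ lie in $\mathcal T$. So \eqref{claim} gives $|\ph(\Do)|\le2^kK\Lambda^N\le e^{A\Omega(\Lambda)}$, which is the proposition.

By a), the claim holds for $X<1$. So let $X\ge1$, and assume it for all terms of gain at least $a_0^{-2}\rho(g)$. The operator $W$ preserves gains and denominators. By c) it therefore suffices to prove $|\ph(g)|\le\frac12KX^N$ in the following three cases for the slope $a$ of $g$.

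\rmrk{Case $|a|\le a_0$}
If $a=0$, then $|\ph(g)|\le1$. Otherwise the terms of $Eg$ lie in $\mathcal T$, and b) gives $|\ph(g)|\le1+O(|a|^{2N+1-k})KX^N$. For large $A$ we get $|\ph(g)|\le2^{-k-3}KX^N$ in both situations.

\rmrk{Case $a=\pm1$}
Here $|Eg|_1\le2^{k+1}$. The terms of $Eg$ lie in $\mathcal T$, have gain $\rho(g)$, and fall under the previous case. So $|\ph(g)|\le1+\frac14KX^N$.

\rmrk{Case $0<|a-1|\le1/\ell_0$}
Put $w=1/(1-a)$ and $\ell=|w|$. The bound on the denominator of $v(g)$ gives $\ell_0\le\ell\le k\Lambda^{C_2}$. We use Proposition~\ref{p-id} with
\[
L=\min(\ell^\delta,\Lambda^{1/2},4X)\ge4 .
\]
Put $J=-\sgn(w)\lfloor\ell/2\rfloor$, and $g_j=u^jg$ for $j$ between $0$ and $J$. If $v(g)=\binom{ax}x$, then $v(g_j)=\pm\frac xw\binom{w+j-1}{w+j}$. So $g_j\in\mathcal T$ has slope $1-1/(w+j)$ and gain at least $\rho(g)$, and $\rho(g_J)\ge3\rho(g)$.

Multiply \eqref{id} on the right by $g_j$ and apply $\ph$. By Lemma~\ref{l-near}, the properties c) and d) apply to all terms of $Vg_j$ and $V'g_j$. Summing over $j$, we obtain
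\begin{equation}\label{tel}
|\ph(g)|\le|\ph(g_J)|+|\ph(Rg)|+|\ph(Rg_J)|+\sum_j\bigl(|\ph(Bg_j)|+|V'|_1\bigr),
\end{equation}
with at most $\ell$ values of $j$.

Let $h$ be a term of $R$, or a term of $B$ of non-zero slope. By Lemma~\ref{l-near} we have $\rho(hg_j)\ge\frac12\rho(h)\rho(g)\ge2\rho(g)$. The height of $h$ is at most $\rho(h)^{C_1}\le(\rho(h)/2)^{C_2}$, so $hg_j\in\mathcal T$. If $h$ is a term of $B$ of slope $0$, then the slope of $hg_j$ has absolute value between $\ell^{-2}$ and $\ell^{-3/4}$. In that case we use b). The terms of $E(hg_j)$ lie in $\mathcal T$ and have gain at least $\ell\rho(g)\ge L\rho(g)$, and $|E(hg_j)|_1\ll\ell^{2k}$.

We now insert the two induction hypotheses and Lemma~\ref{l-num} with $c=2$. The first three summands in \eqref{tel} are together at most
\[
\Bigl(3^{-N}+2\sum_\rho\rho^{C_1-A/10}\Bigr)KX^N .
\]
The summands $|V'|_1$ and the errors from b) are together at most
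\[
2\ell L^{C_1}Z(L)\le2\ell\,(L/2)^N\le2k\Lambda^{C_2}(\log\Lambda)^AX^N\le2k\Lambda^{C_2-A/40}KX^N .
\]
The rest of the contribution of $B$ vanishes if $L=4X$, by a). Otherwise $\ell\le L^{C_3}$ for a constant $C_3$, and this contribution is
\[
\ll\ell^{2k+1}L^{C_1-A/10}KX^N\le L^{(2k+1)C_3+C_1-A/10}KX^N .
\]
For large $A$ the total is at most $\frac12KX^N$. This proves \eqref{claim}.
\end{proof}

\rmrk{Remark}
In this induction the exponent grows by a constant each time $\Lambda$ is squared. That is the origin of the factor $\log\log$ in Theorem~\ref{A}.

\section{Growth of the solutions}\label{s-gr}

\begin{prop}\label{p-gr}
There is a constant $A$ with the following property. Let $P$ be a holomorphic solution of \eqref{sys}, with $|G|_\G\le1$ and with $\|P\|\le e^{2\eta/y}$ on $\Sigma$. Then $\sn P_{1/t}\ll e^{A\Omega(t)}$ for $t\ge1$, uniformly in $P$.
\end{prop}

\begin{proof}
Put $M(t)=\sn P_{1/t}$. We first take $\ell_0$ in Lemma~\ref{l-near} large, and then take $A$ large, at least as in Proposition~\ref{p-Z}. Implied constants do not depend on $\ell_0$, $A$ or $\Lambda$. Let $\Lambda\ge\Lambda_0$, let $N$ be as in Lemma~\ref{l-num}, and put
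\[
K=\sup_{1\le t\le\Lambda}M(t)\,t^{-N}<\infty .
\]
We will show that for $\tau\in\Sigma$ with $1\le t=1/\im\tau\le\Lambda$,
\begin{equation}\label{goal}
\|P\|(\tau)\le(\tfrac12K+C)\,t^N ,
\end{equation}
where $C$ does not depend on $\Lambda$ or $P$. Then $K\le2C+e^{2\eta}$, and the inequality $M(\Lambda)\le K\Lambda^N$ gives the proposition.

The substitution $P\mapsto\overline{P(-\bar\tau)}$ preserves the hypotheses and the function $M$, so we may assume $\re\tau\ge0$. For $t\le10\ell_0$ the hypothesis on $P$ gives \eqref{goal}. Let $t>10\ell_0$, and write
\[
w=\frac1{1-\tau}=X+iY,\qquad\ell=|w| .
\]
Then $X>0$ and $t=\ell^2/Y\ge\ell$.

\rmrk{Away from the cusp}
If $\ell\le\ell_0$, then $|\tau|\le1-1/(2\ell_0)$. By \eqref{sys} and \eqref{lag},
\[
\|P\|(\tau)\ll t^{\kappa/2}+|\tau|^{1-k}M(|\tau|^2t)\le t^{\kappa/2}+K\max\bigl(|\tau|^{2N+1-k}t^N,\ t^{k-1}\bigr).
\]
This gives \eqref{goal} for large $A$.

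\rmrk{The corrected function}
Let $\ell>\ell_0$. We use Proposition~\ref{p-id} with $L=\ell^\delta$, which satisfies $36\le L\le\Lambda^{1/2}$, and put $F=P|(1+R)$. Consider points $\tau'=1-1/w'$ with
\[
\ell/3\le|w'|\le3\ell,\qquad t':=1/\im\tau'\le3t .
\]
Lemma~\ref{l-near} gives $\im\gamma_h\tau'\ge\rho(h)/(2t')$ for the terms $h$ of $R$ and $B$. So, by Lemma~\ref{l-num} with $c=2$,
\begin{equation}\label{PR}
\|P|R\|(\tau')\le O(1)\sum_\rho\rho^{C_1}Z(\rho)\,M(2t'/\rho)\le\tfrac1{10}Kt'^N\qquad\text{if }t'\le t.
\end{equation}

By \eqref{sys} and \eqref{id} we have $F|(1-u)=G|V'-P|B$. For the terms $h$ of $B$ of slope $0$ we write $P|h=P|Wh+G|h$. The point $-1/\gamma_h\tau'$ has modulus at most $\ell^2$ and height at least $\ell/t'$. Every term $h$ that occurs has $\|G|h\|(\tau')\ll t^\kappa$. Hence
\[
\|F|(1-u)\|(\tau')\ll L^{C_1}Z(L)\bigl(t^\kappa+\ell^{2k}M(6t/L)\bigr).
\]
We have $L^{C_1}Z(L)\le L^N\le t^{N/10}$. With Lemma~\ref{l-num} for $c=6$ we get, for large $A$,
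\begin{equation}\label{Fu}
\|F|(1-u)\|(\tau')\ll t^{N/2}+\ell^{-2}Kt^N .
\end{equation}

We will deduce that
\begin{equation}\label{Fb}
\|F\|(\tau)\ll K(0.9\,t)^N+\ell\,\bigl(t^{N/2}+\ell^{-2}Kt^N\bigr).
\end{equation}
Together with \eqref{PR} at $\tau'=\tau$, this gives \eqref{goal} for large $\ell_0$ and $A$.

\rmrk{Case $X\ge Y/2$}
Sum \eqref{Fu} over the points $w'=w-j$ with $1\le j\le\lfloor X/2\rfloor$. All of them have $t'\le t$, and the last one has $t'\le0.9\,t$. At the last point $\|F\|\le2K(0.9\,t)^N$, by \eqref{PR}. This gives \eqref{Fb}.

\rmrk{Case $X\le Y/2$}
Write $\mu=e^{2\pi i\alpha}$ with $0\le\alpha\le\frac78$, and put
\[
\Pi(z)=\frac{e^{2\pi i(1-\alpha)z}}{e^{2\pi iz}-1},\qquad\text{so that }\Pi(z+1)=\mu^{-1}\Pi(z).
\]
Then $F_1(w)=\oint F_1(w')\,\Pi(w'-w)\,dw'$, where we integrate over the boundary of the rectangle $|\re w'-X|\le\frac12$, $Y/2\le\im w'\le2Y$. On this boundary $t'\le3Y\le3t$, and $\Pi(w'-w)$ is bounded.

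The two vertical sides combine to an integral of $(F|(1-u))_1$, to which \eqref{Fu} applies. On the lower side $t'\le0.9\,t$, so that $\|F\|\ll K(0.9\,t)^N$ by \eqref{PR}. On the upper side $|\Pi|\ll e^{-\pi Y/4}$, and the hypothesis on $P$ gives $\|F\|\ll(1+|R|_1)e^{6\eta Y}$. Since $6\eta<\pi/4$ and $|R|_1\le L^N$, this side contributes $O(t^{N/2})$. This gives \eqref{Fb}.
\end{proof}

\section{Proof of Theorems \ref{A} and \ref{B}}\label{s-pf}

\subsection{From solutions to linear forms}\label{ss-lin}
Let $e_\tau(x)=e^{\pi i\tau|x|^2}$, so that $\hat e_\tau=(\tau/i)^{-\kappa}e_{-1/\tau}$.

Let $P$ be as in Proposition~\ref{p-gr}. Since $P|\Delta=0$, we have $P=\sum_{j<k}\tau^jp_j(\tau)$, with holomorphic functions $p_j$ of period $2/k$. Each $p_j$ is a combination of $k$ translates of $P$ with polynomial coefficients, so it has no Fourier terms of negative order. The terms of order zero add up to a polynomial. This polynomial vanishes, since $P(iy)\to0$ as $y\to\infty$. Computing the $n$-th Fourier coefficients at height $1/n$, we find
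\begin{equation}\label{exp}
P(\tau)=\sum_{n\ge1}\sum_{j<k}p_{n,j}\,(\pi i\tau)^je^{\pi ikn\tau},\qquad p_{n,j}\ll e^{A\Omega(n)}.
\end{equation}
Define
\[
\mathcal L_P(f)=\sum_{n\ge1}\sum_{j<k}p_{n,j}\Bigl(\frac1{2r}\frac d{dr}\Bigr)^jf\,\Big|_{r=\sqrt{kn}} .
\]
This is a combination of the numbers $f^{(j)}(\sqrt{kn})$ with coefficients $\ll e^{A\Omega(n)}$. We have $\mathcal L_P(e_\tau)=P(\tau)$, and hence
\begin{equation}\label{LP}
\mathcal L_P(e_\tau-\sigma\hat e_\tau)=\bigl(P|(1-W)\bigr)(\tau).
\end{equation}

\subsection{Proof of Theorem \ref{A}}
The functions $G_r(\tau)=(e_\tau-\sigma\hat e_\tau)(r)$, for $r\ge0$, lie in $\G$ and have norm at most $2$. Choose a finite set $S_\sigma$ such that the $G_s$ with $s\in S_\sigma$ form a basis of the span of all $G_r$ in $\G/\G_0$. This set is empty if $d\ge d_0(k)$. Then
\[
G_r-\sum_{s\in S_\sigma}c_s^\sigma(r)\,G_s\in\G_0 ,
\]
with bounded functions $c_s^\sigma$. Propositions \ref{p-sol} and \ref{p-gr} give a solution $P$ of \eqref{sys} for this element of $\G_0$, with bounds that are uniform in $r$. By \eqref{LP}, the identity
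\begin{equation}\label{half}
(f-\sigma\hat f)(r)=\mathcal L_P(f-\sigma\hat f)+\sum_{s\in S_\sigma}c_s^\sigma(r)\,(f-\sigma\hat f)(s)
\end{equation}
holds for all $f=e_\tau$. The average of \eqref{half} over the two signs is the formula in Theorem~\ref{A}. So it remains to extend \eqref{half} to the functions in the theorem.

For $b>0$ put
\[
|f|_{(b)}=\max_{|\alpha|<k}\,\sup_x\,e^{b\Omega(|x|)}\bigl(|\partial^\alpha f(x)|+|\partial^\alpha\hat f(x)|\bigr).
\]
Since $\Omega(n)\sim2\Omega(\sqrt{kn})$, both sides of \eqref{half} are continuous for $|\cdot|_{(3A)}$. Let $f$ be as in the theorem. All derivatives of $f$ and $\hat f$ are bounded. So the Landau--Kolmogorov inequality on unit balls gives $|f|_{(4A)}<\infty$.

For $0<\e<1$ let
\[
f_\e(x)=\e^{-d/2}\int_{\RR^d}f(z)\,e^{-\pi\e|x|^2-\pi|x-z|^2/\e}\,dz .
\]
This arises from $f$ by a convolution with a Gaussian and a multiplication by a Gaussian, and the Fourier transform interchanges these two operations. Both are bounded for $|\cdot|_{(4A)}$, uniformly in $\e$, because $\Omega(s+t)\le\Omega(s)+\Omega(t)+O(1)$. Since $f_\e\to f$ in the Schwartz space, it follows that $|f_\e-f|_{(3A)}\to0$.

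For fixed $\e$ the integral converges for the norm $|\cdot|_{(3A)}$. As $f$ is radial, we may average the integrand over the rotations of $x$. For fixed $z$ expand $e^{2\pi x\cdot z/\e}$ in its power series. This writes the averaged integrand as a norm-convergent series in the functions $|x|^{2n}e^{-\pi(\e+1/\e)|x|^2}$. These are multiples of derivatives of $e_\tau$ with respect to $\tau$, so they lie in the closed span of the $e_\tau$. Hence $f_\e$ and $f$ lie in that closed span, and \eqref{half} holds for $f$.\qed

\subsection{Proof of Theorem \ref{B}}
Let $\mathcal N_\sigma$ be the Banach space of holomorphic solutions of \eqref{sys} with $G=0$ for which the norm $\sup_\Sigma e^{-2\eta/y}\|P\|$ is finite. On its unit ball, $e^{-2\eta/y}\|P\|$ tends to $0$ uniformly as $y\to0$, by Proposition~\ref{p-gr}. It also does so as $y\to\infty$, by \eqref{exp}. By Montel's theorem the unit ball is compact. So $\mathcal N_\sigma$ has finite dimension.

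Write a relation as in the theorem in the form $\mathcal L(f)+\tilde{\mathcal L}(\hat f)=0$. Applying it to $f=e_\tau-\sigma\hat e_\tau$, we see that $\tau\mapsto(\mathcal L-\sigma\tilde{\mathcal L})(e_\tau)$ lies in $\mathcal N_\sigma$. These two functions determine all coefficients of $\mathcal L$ and $\tilde{\mathcal L}$. So the space of relations embeds in $\mathcal N_1\oplus\mathcal N_{-1}$.\qed

\subsection{Related work}
Testing on Gaussians is the method of \cite{RV}, and expansions like \eqref{exp} occur for $k=2$ in \cite{CKMRV}. Spaces of functions that decay, together with their Fourier transform, like $e^{-b\omega}$ for a subadditive weight $\omega$ were studied by Bj\"orck \cite{Bj}. The weight $\log(1+|x|)$ gives the Schwartz space, and Theorem~\ref{A} covers the radial functions in the space with weight $\Omega(|x|)$.

\end{document}
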